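# The exact critical jump for oriented and unoriented $1/|x-y|^2$ percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider independent percolation on $\mathbb Z$ in which an edge of length $k$ is open with probability asymptotic to $\beta/k^2$. Marchetti, Sidoravicius and Vares proved that oriented percolation occurs if $\beta>1$ and the nearest-neighbour probability is close enough to $1$. We describe the transition itself. The oriented percolation probability $\theta$ is either $0$ or at least $\beta^{-1/2}$. It equals $\beta^{-1/2}$ at every critical point, and it is continuous on the percolating region. The proof also gives $\beta\theta^2=1$ at criticality for unoriented percolation, which is the Imbrie–Newman conjecture for that model. Finally, we extend the theorem of Marchetti, Sidoravicius and Vares to random-cluster measures with any cluster weight, as they conjectured.

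## 1. Introduction

### 1.1 Setting

A *kernel* is a sequence $J=(J_k)_{k\ge1}$ in $[0,\infty)$ such that
$$\beta(J):=\lim_{k\to\infty}k^2J_k\in(0,\infty).$$
We give the set $\mathcal K$ of kernels the metric $\sup_k k^2|J_k-J'_k|$. Under $\mathbb P=\mathbb P_J$, each edge $\{x,y\}\subset\mathbb Z$ is open independently with probability $1-e^{-J_{|x-y|}}$. All intervals are intervals of integers.

We treat two models together. In the *unoriented* model, a *path* is a sequence of vertices in which consecutive vertices are joined by open edges. In the *oriented* model the sequence must also be increasing. Write $x\to y$ if there is a path from $x$ to $y$, and put
$$C(x)=\{y:x\to y\}\ni x,\qquad \theta(J)=\mathbb P_J(|C(0)|=\infty).$$
The model of [MSV] has $1-e^{-J_1}=p\in[0,1)$ and $J_k=\beta/k^2$ for $k\ge2$. For that model we write $\theta(p,\beta)$.

### 1.2 Previous results

**Oriented percolation.** Answering a question of Newman and Schulman [NS], Marchetti, Sidoravicius and Vares [MSV] proved that $\theta(p,\beta)\to1$ as $p\uparrow1$, for every $\beta>1$. By stochastic comparison, their result covers the random-cluster model with cluster weight $q>1$ when $\beta>q$. An early preprint version announced the range $\beta>1$ for all $q\geq 1$. The later version states this as a belief without a full proof (Remark 2 after the main theorem).

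**Unoriented percolation.** Percolation for $\beta>1$ and $p$ near $1$ is due to [NS]. Imbrie and Newman [IN] proved it for random-cluster measures with $q\ge1$. Aizenman and Newman [AN] proved that $\theta>0$ implies $\beta\theta^2\ge1$. Duminil-Copin, Garban and Tassion [DGT] gave short proofs of these results. They note that their existence proof works for all $q>0$, and that their method recovers known results on directed percolation.

**The size of the jump.** The assertion that $\beta\theta^2=1$ at the critical point goes back to [IN] and is known as the Imbrie–Newman conjecture. Bäumler and Hutchcroft [BH] proved an analogue on the hierarchical lattice. A recent preprint of Bhattacharya [Bh] establishes the corresponding identity for the Ising chain, using the Lee–Yang theorem and spin correlation inequalities. To my knowledge, the identity was not known for percolation on $\mathbb Z$, oriented or unoriented.

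### 1.3 New results

**Theorem 1.** *The following hold in both the oriented and the unoriented model.*

*(a) If $\theta(J)>0$, then $\beta(J)\theta(J)^2\ge1$.*

*(b) If $\beta(J)\theta(J)^2>1$, then $\theta$ is continuous at $J$. In particular, $\theta>0$ in a neighbourhood of $J$.*

*(c) The set $\mathcal P=\{J:\theta(J)>0\}$ is closed in $\mathcal K$, the restriction of $\theta$ to $\mathcal P$ is continuous, and*
$$\partial\mathcal P=\{J:\beta(J)\theta(J)^2=1\}.$$

Part (a) for the unoriented model is the theorem of [AN], which we quote. Everything else is proved below.

**Corollary 2.** *The following hold in both models.*

*(i) For every $\beta>1$ there is $p_c\in[0,1)$ such that $\theta(p,\beta)>0$ if and only if $p\ge p_c$. The function $\theta(\cdot,\beta)$ is continuous on $[p_c,1)$ and tends to $1$ as $p\uparrow1$. If $p_c>0$, then*
$$\theta(p_c,\beta)=\beta^{-1/2}.$$

*(ii) For every $p\in[0,1)$ there is $\beta_c\in(1,\infty)$ such that $\theta(p,\beta)=0$ for $\beta<\beta_c$ and $\theta(p,\beta_c)=\beta_c^{-1/2}$.*

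*(iii) For every kernel $J$ there is $s_c\in(0,\infty)$ such that $\theta(sJ)=0$ for $s<s_c$ and $\theta(s_cJ)=(s_c\beta(J))^{-1/2}$.*

The case $p_c=0$ in (i) is the case in which the model percolates without nearest-neighbour edges.

We next turn to random-cluster measures. Let $q>0$, let $I$ be a finite interval, and let $\xi$ be a partition of $I$. On configurations of the edges inside $I$, define the probability measure
$$\phi_I^\xi(\omega)\propto\mathbb P_J(\omega)\,q^{\kappa(\omega,\xi)}.$$
Here $\kappa(\omega,\xi)$ is the number of unoriented components once the vertices in each class of $\xi$ are identified. The *domain Markov property* says that, given all edges not inside a subinterval $I'$, the edges inside $I'$ have law $\phi_{I'}^{\xi'}$ for some $\xi'$.

A *$(J,q)$-state* is a probability measure on configurations on $\mathbb Z$ whose marginal on each finite interval $I$ is a mixture of the measures $\phi_I^\xi$. Every weak limit of finite-volume random-cluster measures is a state, including the free and wired measures. For $q=1$ the only state is $\mathbb P_J$.

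Call an oriented path *supported* if each of its vertices is an endpoint of an open edge of length one.

**Theorem 3.** *Let $q>0$, $\beta>1$, $n_0\ge2$ and $\delta>0$. There is $\lambda<\infty$ with the following property. Suppose $J$ is a nonnegative sequence with $J_1\ge\lambda$ and $J_k\ge\beta/k^2$ for all $k\ge n_0$. Then in every $(J,q)$-state, with probability at least $1-\delta$, the origin is joined to infinitely many vertices by supported oriented paths.*

This proves the conjecture in Remark 2 of [MSV], and the case $q=1$ contains their main theorem. Theorem 1 concerns independent percolation only. We make no claim about the size of the jump when $q\ne1$.

The main new ingredient for Theorem 1 is the following local connection theorem, which holds for every kernel, including critical ones. Put
$$U^+=\{x:|C(x)|=\infty\},\qquad U^-=\{y:x\to y\text{ for infinitely many }x\}.$$
In the unoriented model $U^+=U^-$. In both models $\mathbb P(0\in U^\pm)=\theta$, by reflection. For $x<y$, write $x\Rightarrow y$ if there is a path from $x$ to $y$ inside $[2x-y,\,2y-x]$. This event depends on finitely many edges.

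**Theorem 4.** *In both models and for every kernel,*
$$\Delta(n):=\mathbb P\big(0\in U^+,\ n\in U^-,\ 0\not\Rightarrow n\big)\longrightarrow0\qquad(n\to\infty).$$
*Consequently $\mathbb P(0\to n)\to\theta^2$.*

### 1.4 Method and tools

Delete all edges longer than $\ell$. Lemma 5 shows that a cluster can then travel only a distance $O(\ell)$, on average, while it is sparse. Lemma 6 shows that an infinite cluster still travels any fixed multiple of $\ell$. So the forward cluster of $0$ and the backward cluster of $n$ are both dense along most of $[0,n]$, and the deleted edges join them. This gives Theorem 4. A coarse-graining then reduces Theorem 1(b) to Theorem 3.

The general plan of finding dense local clusters and then applying a perturbative theorem to blocks is also that of [BH] and [Bh]. The proof of Theorem 3 adapts the overlapping-block renormalisation of [DGT].

We use Harris' inequality, the ergodic theorem, and two further published results.

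* **Uniqueness [AKN].** Translation-invariant irreducible independent bond percolation on $\mathbb Z^d$, of short or long range, almost surely has at most one infinite unoriented cluster. Our models are irreducible because $J_k>0$ for all large $k$.
* **Domination [LSS].** For every $d\in\mathbb N$ and $\pi<1$ there is $\pi'<1$ with the following property. Let $(G_i)_{i\in\mathbb Z}$ be events of probability at least $\pi'$, and suppose that subfamilies with index sets at distance at least $d$ are independent. Then $(\mathbf 1_{G_i})$ stochastically dominates an i.i.d. Bernoulli$(\pi)$ sequence.

## 2. The truncated cluster

In Sections 2–4 we fix a kernel $J$, write $\beta=\beta(J)$ and $\theta=\theta(J)$, and fix $b\geq 1$ with $J_k\le b/k^2$ for all $k$. Thus $\sum_{k>m}J_k\le b/m$ for $m\ge1$.

Let $n\ge\ell\ge1$ be integers. An edge is *short* if its length is at most $\ell$, and *long* otherwise. For $t\ge0$, let $C_t$ be the set of vertices reached from $0$ by paths of short edges inside $[-n,t]$. Define
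$$C_\infty=\bigcup_{t\geq 0}C_t,\qquad R=\sup C_\infty,$$
$$N_t(k)=|C_t\cap(t-k,t]|,\qquad \Lambda_t=\sum_{k=1}^{\ell}J_kN_t(k).$$

Let $\mathcal F_t$ be generated by the edges with both endpoints at most $t$. The set $C_t$ is $\mathcal F_t$-measurable. We have $R\le t$ exactly when all short edges from $C_t$ to $(t,\infty)$ are closed. There are $N_t(k)$ such edges of length $k$, so
$$\mathbb P(R\le t\mid\mathcal F_t)=e^{-\Lambda_t}.\tag{1}$$

Put $\eta=1/(2b)$. Call $t\ge0$ *sparse* if $N_t(k)\le\eta k$ for all $1\le k\le\ell$.

**Lemma 5.** $\ \mathbb E\,\#\{t:0\le t<R,\ t\text{ sparse}\}\le4\ell$.

*Proof.* The event $S_t$ that $t$ is sparse belongs to $\mathcal F_t$. Using (1) twice,
$$\mathbb P(S_t,\,R>t)=\mathbb E\big[\mathbf 1_{S_t}(1-e^{-\Lambda_t})\big]=\mathbb E\big[\mathbf 1_{S_t}\mathbf 1_{\{R\le t\}}(e^{\Lambda_t}-1)\big].\tag{2}$$
Suppose that $t$ is sparse and $R\le t$, and put $d=t-R+1$. Then $N_t(k)=0$ for $k<d$. Hence $\Lambda_t=0$ if $d>\ell$. If $d\le\ell$, then
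$$\Lambda_t\le b\eta\sum_{k=d}^{\ell}\frac1k\le\frac12\Big(1+\log\frac\ell d\Big).$$
Now sum (2) over $t$. In each configuration, the sum inside the last expectation is at most
$$\sum_{d=1}^{\ell}(e\ell/d)^{1/2}\le2\sqrt e\,\ell\le4\ell.\qquad\square$$

**Lemma 6.** *Fix an integer $M\ge1$ and let $\ell=\lfloor n/M\rfloor$. Then $\mathbb P(0\in U^+,\,R\le n)\to0$ as $n\to\infty$.*

*Proof.* We may assume $\theta>0$. Fix $m\ge0$ and define three events.

* $V$: the set $U^+$ meets $[-m,m]$.
* $X_n$: some path of short edges starting in $[-m,m]$ leaves $[-n,n]$.
* $E_n$: all long edges with an endpoint in $[-n,n]$ are closed.

Then $V\cap E_n\subset X_n$. Moreover, for large $n$,
$$\mathbb P(E_n)\ge\exp\big(-2(2n+1)b/\ell\big)\ge c,$$
where $c>0$ depends only on $b$ and $M$.

Since $\ell\to\infty$, there are events $V_n$ depending only on short edges with $\mathbb P(V\triangle V_n)\to0$. The event $V_n\setminus X_n$ is independent of $E_n$. Therefore
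$$c\,\mathbb P(V_n\setminus X_n)\le\mathbb P\big((V_n\setminus X_n)\cap E_n\big)\le\mathbb P(V_n\setminus V)\to0,$$
and so
$$\mathbb P(V\setminus X_n)\to0.\tag{3}$$
In the oriented model, take $m=0$. Then $X_n=\{R>n\}$ and we are done.

In the unoriented model, write $X_n=X_n^+\cup X_n^-$, according to whether the path first leaves $[-n,n]$ on the right or on the left. These two events are increasing and have equal probability. Harris' inequality (the usual square-root trick) and (3) give
$$\limsup_n\mathbb P\big((X_n^+)^c\big)\le\limsup_n\mathbb P(X_n^c)^{1/2}\le\mathbb P(V^c)^{1/2}.$$
With probability tending to one, both of the following hold:

* every finite cluster meeting $[-m,m]$ lies in $[-n,n]$;
* any two points of $U^+\cap[-m,m]$ are joined inside $[-\ell/2,\ell/2]$, hence by short edges.

The second statement follows from uniqueness. When both hold, $X_n^+\cap\{0\in U^+\}$ implies $R>n$. Hence
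$$\limsup_n\mathbb P(0\in U^+,\,R\le n)\le\mathbb P(V^c)^{1/2}.$$
By ergodicity, the right side tends to $0$ as $m\to\infty$. $\square$

## 3. Proof of Theorem 4

Fix an integer $L\ge1$. Put $M=5L$ and $\ell=\lfloor n/M\rfloor$, and let $T_j=(j\ell,(j+1)\ell]$. The intervals $T_0,\dots,T_{M-1}$ lie in $[0,n]$.

**The forward cluster is dense in most places.** Call $j\in\{0,\dots,M-1\}$ *forward-thin* if at least half the points of $T_j$ are sparse. Let $H$ be the number of forward-thin indices. By Lemma 5,
$$\mathbb E[H;\,R>n]\le8.$$
We claim that if $j$ is not forward-thin, then
$$|C_n\cap(T_{j-1}\cup T_j)|\ge\eta\ell/2.\tag{4}$$
To see this, take the largest non-sparse $t\in T_j$. There is $k\le\ell$ with $|C_n\cap(t-k,t]|>\eta k$. Repeat with the largest non-sparse point of $T_j$ that is at most $t-k$, and continue until none is left. The resulting intervals are disjoint, lie in $T_{j-1}\cup T_j$, and cover all non-sparse points of $T_j$. Their total length is therefore at least $\ell/2$, which proves (4).

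**The backward cluster.** Reflect the line by $x\mapsto n-x$ and reverse all paths. This preserves the model and exchanges the roles of $U^+$ and $U^-$. Let $R'$ be the value of $R$ in the reflected configuration, and let $C'\subset[0,2n]$ be the mirror image of its set $C_n$. From every point of $C'$ there is a path of short edges to $n$ inside $[0,2n]$.

Call $j$ *backward-thin* if, for at least half the points $t\in T_j$, the point $n-t$ is sparse in the reflected configuration. As before, the number $H'$ of such indices satisfies $\mathbb E[H';\,R'>n]\le8$. If $j$ is not backward-thin, then
$$|C'\cap(T_j\cup T_{j+1})|\ge\eta\ell/2.\tag{5}$$

**Joining the two clusters.** Call $g\in\{0,\dots,L-1\}$ *useful* if $5g+1$ is not forward-thin and $5g+3$ is not backward-thin. At most $H+H'$ values of $g$ are not useful. By Markov's inequality,
$$\mathbb P\big(R>n,\ R'>n,\ \text{fewer than }L/2\text{ values are useful}\big)\le32/L.\tag{6}$$

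For useful $g$, consider the edges from $C_n\cap(T_{5g}\cup T_{5g+1})$ to $C'\cap(T_{5g+3}\cup T_{5g+4})$. By (4) and (5) there are at least $(\eta\ell/2)^2$ of them. They go from left to right, and their lengths $k$ satisfy $\ell<k<5\ell$. So they are long, and $J_k\ge\beta/(50\ell^2)$ when $n$ is large. If one of them is open, then $0\Rightarrow n$.

The sets $C_n$ and $C'$ and the useful values are determined by the short edges. Condition on the short edges, and suppose at least $L/2$ values are useful. The probability that all the long edges just described are closed is then at most $e^{-\beta\eta^2L/400}$. Combining this with (6) and with Lemma 6, applied to both $R$ and $R'$, we get
$$\limsup_n\Delta(n)\le32/L+e^{-\beta\eta^2L/400}.$$
Letting $L\to\infty$ gives $\Delta(n)\to0$.

Finally, $\mathbb P(0\in U^+,\,n\in U^-)\to\theta^2$ because the product measure is mixing. Finite clusters are bounded, so $\mathbb P(0\to n,\ 0\notin U^+)\to0$. By reflection, $\mathbb P(0\to n,\ n\notin U^-)\to0$ as well. Hence $\mathbb P(0\to n)\to\theta^2$. $\square$

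## 4. Proof of Theorem 1(a) in the oriented model

We refine the argument of Lemma 5. In the oriented model $C_t=C_\infty\cap[0,t]$, and these sets do not depend on $n$. Suppose, for a contradiction, that $\theta>0$ and $\beta\theta^2<1$.

**Step 1: constants.** For $r\ge1$ put
$$\theta_r=\mathbb P(|C(0)|>r),\qquad B=\{x:\ x'\to x\text{ for some }x'\le x-r\}.$$
Both $\theta_r$ and $\mathbb P(0\in B)$ decrease to $\theta$ as $r\to\infty$. We can therefore fix $r$, $\rho>\mathbb P(0\in B)$ and $\beta_1>\beta$ such that
$$\gamma:=\beta_1\rho\,\theta_r<1.$$
The constants $c_1,c_2,c_3$ below do not depend on $\ell$ or $t$.

The random set $B$ is stationary, and $C_\infty\subset B\cup[0,r)$. By the ergodic theorem, $\sup_k\big(|B\cap(-k,0]|-\rho k\big)$ is almost surely finite. So there is $c_1$ such that the event
$$A_t=\{N_t(k)\le\rho k+c_1\text{ for all }k\ge1\}\in\mathcal F_t$$
has probability at least $1-\theta/2$ for all $t$ and $\ell$. Since $J$ is summable and $J_k\le\beta_1/k^2$ for large $k$, on $A_t$ we have
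$$\theta_r\sum_{k=d}^{\ell}J_kN_t(k)\le c_2+\gamma\log^+(\ell/d)\qquad\text{for all }d\ge1.\tag{7}$$

**Step 2: the cluster may die soon after $t$.** Put $N=r\lceil2b(1+\log\ell)\rceil$ and
$$D_t=\big\{|C_\infty\cap(t,\infty)|\le N,\ \ R\le t+r\ell\big\}.$$
We claim that
$$\mathbb P(D_t\mid\mathcal F_t)\ge\tfrac12e^{-\theta_r\Lambda_t}.\tag{8}$$

Let $Y$ be the set of $y>t$ joined to $C_t$ by an open short edge. Every point of $C_\infty\cap(t,\infty)$ is reached from $Y$ by short edges. So $D_t$ occurs if

1. $|C(y)|\le r$ for every $y\in Y$, and
2. $|Y|\le2b(1+\log\ell)$.

For $y>t$, let $h(y)$ be the sum of $J_{y-x}$ over $x\in C_t$ with $y-x\le\ell$. Then $\sum_{y>t}h(y)=\Lambda_t$. The sets $C(y)$ with $y>t$ depend only on edges with both endpoints greater than $t$. By Jensen's inequality, the conditional probability of the first event is
$$\mathbb E\Big[\exp\Big(-\sum_{y>t}h(y)\mathbf 1_{\{|C(y)|>r\}}\Big)\,\Big|\,\mathcal F_t\Big]\ge e^{-\theta_r\Lambda_t}.$$
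The second event has conditional probability at least $1/2$, because
$$\mathbb E\big[|Y|\mid\mathcal F_t\big]\le\Lambda_t\le b(1+\log\ell).$$
Given $\mathcal F_t$, both events are decreasing in the remaining edges. Harris' inequality now gives (8).

By (1), almost surely $R>t$ implies $\Lambda_t>0$. Hence (8) yields
$$\sum_{t\ge0}\mathbb P(A_t,\,R>t)\le\sum_{t\ge0}\mathbb P(A_t,\,\Lambda_t>0)\le2\,\mathbb E\sum_{t\ge0}\mathbf 1_{A_t\cap D_t\cap\{\Lambda_t>0\}}\,e^{\theta_r\Lambda_t}.\tag{9}$$

**Step 3: a deterministic bound on the last sum.** Fix a configuration. Let $t_0$ be the least $t\ge0$ for which $D_t$ occurs; if there is none, the sum is zero. Put $S=C_\infty\cap(t_0,\infty)$, so that $|S|\le N$.

A nonzero term has $t_0\le t<R+\ell\le t_0+(r+1)\ell$. Thus $d:=t-t_0+1$ lies in $[1,(r+1)\ell]$. There are two kinds of nonzero terms.

* *$S$ meets $(t-N,t]$.* There are at most $N^2$ such $t$. By (7) applied to the whole sum, each contributes at most $e^{c_2}\ell^\gamma$.
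* *$S$ does not meet $(t-N,t]$.* For $k<d$ we have $N_t(k)=|S\cap(t-k,t]|$. This is $0$ if $k\le N$, and at most $N$ otherwise. So the lengths $k<d$ contribute at most $N\sum_{k>N}J_k\le b$ to $\Lambda_t$. By (7), the term is at most $e^{b+c_2}\max(1,\ell/d)^\gamma$.

Since $\gamma<1$ and $N=O(\log\ell)$, the total is $O(\ell)$. By (9),
$$\sum_{t\ge0}\mathbb P(A_t,\,R>t)\le c_3\ell.\tag{10}$$

**Step 4: contradiction.** Fix $M$, take $n=M\ell$, and let $\ell\to\infty$. Lemma 6 gives $\mathbb P(R>n)\ge\theta-o(1)$. Hence $\mathbb P(A_t,\,R>t)\ge\theta/2-o(1)$ uniformly in $0\le t\le n$. Then (10) gives $M\theta/2\le c_3$, which is false for large $M$. $\square$

## 5. Proof of Theorem 3

**Scales.** Fix $\rho\in(1/2,1)$ with $\gamma:=\beta\rho^2>1$, and fix $a\in(1/\gamma,1)$. Put $\bar q=\max(q,1)$. For a large integer $L_0$, define
$$L_j=2^jL_0,\qquad D_j=\lceil L_j^a\rceil,\qquad K_0=1,\quad K_{j+1}=L_jK_j,$$
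$$\rho_0=1,\qquad\rho_{j+1}=\rho_j-\frac{2D_j+2}{L_j}.$$
Since $a<1$, we have $\rho_j\ge\rho$ for all $j$ once $L_0$ is large.

At level $j$, the *cells* are $Q_i=[iK_j,(i+1)K_j)$, and *block $i$* is $Q_i\cup Q_{i+1}$. Call block $i$ *good* if there are sets $A_i\subset Q_i$ and $B_i\subset Q_{i+1}$ such that

* $|A_i|\ge\rho_jK_j$ and $|B_i|\ge\rho_jK_j$;
* in the configuration restricted to the block, every point of $A_i$ is joined to every point of $B_i$ by a supported oriented path.

For a good block, choose $A_i$ and $B_i$ by a fixed rule from the configuration inside the block. Other blocks are *bad*.

If blocks $i$ and $i+1$ are good, then $B_i\cap A_{i+1}\ne\emptyset$, because both sets fill more than half of $Q_{i+1}$. This gives the following.

> **Chaining.** If $i\le i'$ and blocks $i,\dots,i'$ are good, then every point of $A_i$ is joined to every point of $B_{i'}$ by a supported oriented path, each edge of which lies inside one of these blocks.

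Let $u_j=\max_\xi\phi_I^\xi(I\text{ is bad})$, where $I$ is a level-$j$ block. We will show that
$$u_{j+1}\le2L_j^2u_j^2+c\,L_j^{1-a\gamma}u_j,\tag{11}$$
with $c$ depending only on $q$, $\gamma$ and $n_0$.

**Proof of (11).** Write $L,D,K$ for $L_j,D_j,K_j$. Work under any $\phi_I^\xi$ on the level-$(j+1)$ block $I=[0,2LK)$. It contains the level-$j$ blocks $0,\dots,2L-2$.

*No bad block.* By chaining, $I$ is good, with the sets
$$A=\bigcup_{0\le i\le L-1}A_i,\qquad B=\bigcup_{L-1\le i'\le2L-2}B_{i'}.\tag{12}$$

*Two disjoint bad blocks.* By the domain Markov property, this has probability at most $2L^2u_j^2$.

*The remaining case.* For some $h$, the following event $F_h$ occurs: block $h$ is bad, and all blocks other than $h$ and $h+1$ are good. Each $F_h$ has probability at most $u_j$.

On $F_h$, remove from both unions in (12) the indices in $W=[h-D,\,h+1+D]$. Each union keeps at least $(L-2D-2)\rho_jK\ge\rho_{j+1}K_{j+1}$ points. If two remaining indices $i\le i'$ lie on the same side of $W$, then $A_i$ is joined to $B_{i'}$ by chaining. In particular, $I$ is good unless $W\subset[0,2L-2]$.

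Suppose then that $W\subset[0,2L-2]$, and put
$$X=\bigcup_{s=1}^DB_{h-s},\qquad Y=\bigcup_{t=1}^DA_{h+1+t}.$$
By chaining, a single open edge from $X$ to $Y$ makes $I$ good.

The sets $B_{h-s}$ and $A_{h+1+t}$ lie in cells whose indices differ by $s+t\ge2$. So no edge from $X$ to $Y$ lies inside a level-$j$ block. The edges between these two sets have lengths between $(s+t-1)K$ and $(s+t+1)K$. Grouping the pairs $(s,t)$ by $m=s+t$,
$$\Sigma:=\sum_{x\in X,\,y\in Y}J_{y-x}\ \ge\ \beta\rho^2\sum_{m=n_0+1}^{D}\frac{m-1}{(m+1)^2}\ \ge\ \gamma\log D-c',$$
where $c'$ depends only on $\gamma$ and $n_0$.

Condition first on the edges inside the level-$j$ blocks. This determines $F_h$, $X$ and $Y$. Then condition on all other edges of $I$ except those from $X$ to $Y$. By chaining, the conditioned edges already put all of $X$ in one unoriented component, and likewise all of $Y$.

Consequently, opening a nonempty set of edges from $X$ to $Y$ lowers $\kappa(\omega,\xi)$ by an amount $\sigma\in\{0,1\}$ that does not depend on the set. The conditional probability that all these edges are closed is therefore
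$$\frac{e^{-\Sigma}}{e^{-\Sigma}+q^{-\sigma}(1-e^{-\Sigma})}\le\bar q\,e^{-\Sigma}\le\bar q\,e^{c'}L^{-a\gamma}.$$
Summing over the fewer than $2L$ values of $h$ proves (11).

**Induction.** Take $L_0$ so large that also
$$2/L_0+cL_0^{1-a\gamma}\le1/8\qquad\text{and}\qquad\sum_j2L_j^{-2}\le\delta.$$
A level-$0$ block is good exactly when its one edge is open. So $u_0\le\bar qe^{-\lambda}\le L_0^{-3}$ when $\lambda$ is large. By (11), $u_j\le L_j^{-3}$ implies $u_{j+1}\le u_j/8\le L_{j+1}^{-3}$. Thus $u_j\le L_j^{-3}$ for all $j$.

It follows that in any state, with probability at least $1-\delta$, the level-$j$ blocks $0,\dots,2L_j-2$ are good for every $j$. On this event, let $S$ be the set of vertices reached from $0$ by supported oriented paths. We claim that $S$ contains more than half of $[K_j,2K_j)$ for every $j$.

For $j=0$ this holds because $\{0,1\}$ is open. If it holds for $j$, then $S$ meets the level-$j$ set $A_1$. By chaining, $S$ contains $B_i$ for $L_j-1\le i\le2L_j-2$. These sets fill more than half of $[K_{j+1},2K_{j+1})$, which proves the claim. Hence $S$ is infinite. $\square$

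## 6. Proofs of Theorem 1(b), (c) and Corollary 2

### 6.1 Upper semicontinuity

We have $\theta(J)=\inf_r\mathbb P_J\big(C(0)\not\subset[-r,r]\big)$. The event on the right depends only on the edges meeting $[-r,r]$. Under the standard coupling of $\mathbb P_J$ and $\mathbb P_{J'}$, these edges all agree except with probability at most $2(2r+1)\sum_k|J_k-J'_k|$. So $\theta$ is an infimum of continuous functions on $\mathcal K$, and is upper semicontinuous.

### 6.2 Proof of Theorem 1(b)

Write $\beta=\beta(J)$ and $\theta=\theta(J)$, and assume $\beta\theta^2>1$. Fix $\delta>0$. By Section 6.1, it suffices to show that $\theta(J')\ge\theta-4\delta$ for all $J'$ near $J$.

**Step 1: constants.** Choose $\rho\in(0,\theta)$ and $\beta_1<\beta$ with $\beta_*:=\beta_1\rho^2>1$. Let $\mathbb Q_\pi$ be independent percolation in which

* edges of length $1$ are open with probability $\pi$;
* edges of lengths $2,\dots,8$ are closed;
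* edges of length $k\ge9$ are open with probability $1-e^{-\beta_*/k^2}$.

By Theorem 3 with $q=1$, we can fix $\pi<1$ such that, with $\mathbb Q_\pi$-probability at least $1-\delta$, a given vertex is joined to infinitely many vertices by supported oriented paths. Let $\pi'$ be given by [LSS] for this $\pi$ and $d=7$. Fix $\varepsilon\in(0,\delta)$ with $1-4\varepsilon\ge\pi'$.

**Step 2: local events.** Let $U=U^+\cap U^-$. By Harris' inequality, $\mathbb P_J(0\in U)\ge\theta^2>0$. So $\min(U\cap[0,\infty))$ is almost surely finite. Approximate this random variable by a function of finitely many edges. We obtain an integer $m$ and a random variable $Z\in\{0,\dots,m\}$, determined by the edges inside $[-m,m]$, such that
$$\mathbb P_J(Z\notin U)\le\varepsilon.$$

Let $K>m$ and $Q_i=[iK,(i+1)K)$. Let $z_i\in[iK,iK+m]$ be $iK$ plus the value of $Z$ on the configuration translated by $-iK$. Define
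$$O_i=\{y\in Q_i:\ y>z_i,\ z_i\Rightarrow y\},\qquad I_i=\{x\in Q_{i-1}:\ x\Rightarrow z_i\}.$$
Call $i$ *rich* if $|O_i|\ge\rho K$ and $|I_i|\ge\rho K$. Put
$$G_i=\{i\text{ and }i+1\text{ are rich, and }z_i\Rightarrow z_{i+1}\}.$$
The objects $z_i,O_i,I_i,G_i$ are determined by the edges inside $\big((i-3)K,(i+4)K\big)$. In particular, they depend only on edges of length at most $7K$. Subfamilies of $(G_i)$ at distance at least $7$ are independent.

**Step 3: the events $G_i$ are likely.** In this step we work under $\mathbb P_J$ and let $K\to\infty$ with $m$ fixed. Call a pair $x<y$ a *failure* if $x\in U^+$, $y\in U^-$ and $x\not\Rightarrow y$. Theorem 4 has two consequences.

* The probability of a failure with $x\in[0,m]$ and $y\in[K,K+m]$ tends to $0$.
* The expected number of failures with one point in $[0,m]$ and the other in $[-K,K]$ is at most $2(m+1)\sum_{n\le2K}\Delta(n)=o(K)$.

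Suppose $z_0\in U$. Then each $y\in U^-\cap Q_0$ with $y>m$ belongs to $O_0$, unless $(z_0,y)$ is a failure. Likewise each $x\in U^+\cap Q_{-1}$ belongs to $I_0$, unless $(x,z_0)$ is a failure. By the ergodic theorem, $|U^-\cap Q_0|/K$ and $|U^+\cap Q_{-1}|/K$ both tend to $\theta>\rho$. Hence
$$\mathbb P_J(z_0\in U,\ 0\text{ is not rich})\to0,$$
and the same holds for the index $1$. It follows that
$$\mathbb P_J(G_0)\ge1-2\varepsilon-o(1),\qquad\mathbb P_J(0\Rightarrow z_1)\ge\theta-\varepsilon-o(1).$$

**Step 4: perturbing the kernel.** Fix $K$ so large that both error terms are smaller than $\varepsilon$, and that $k^2J_k\ge(\beta+\beta_1)/2$ for all $k>K$. The events $G_0$ and $\{0\Rightarrow z_1\}$ depend on finitely many edges. So for all $J'$ close enough to $J$,
$$\mathbb P_{J'}(G_i)\ge1-4\varepsilon,\qquad\mathbb P_{J'}(0\Rightarrow z_1)\ge\theta-3\varepsilon,\qquad J'_k\ge\beta_1/k^2\ \text{ for }k>K.\tag{13}$$

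**Step 5: the coarse graph.** Under $\mathbb P_{J'}$, define a random graph on $\mathbb Z$ as follows.

* The edge $\{i,i+1\}$ is open when $G_i$ occurs.
* If $j-i\ge9$ and both $i$ and $j$ are rich, the edge $\{i,j\}$ is open when some open edge joins $O_i$ to $I_j$.
* If $j-i\ge9$ and one of $i,j$ is not rich, the edge $\{i,j\}$ is opened by an independent coin, with probability $1-e^{-\beta_*/(j-i)^2}$.
* All other edges are closed.

For $j-i\ge9$, the edges from $Q_i$ to $Q_{j-1}$ have lengths strictly between $7K$ and $(j-i)K$. Different pairs $(i,j)$ use disjoint sets of these edges. So, given all original edges of length at most $7K$, the coarse edges of length at least $9$ are independent. By (13), each is open with probability at least
$$1-\exp\Big(-(\rho K)^2\frac{\beta_1}{(j-i)^2K^2}\Big)=1-e^{-\beta_*/(j-i)^2}.$$
By (13) and [LSS], the coarse edges of length one dominate an i.i.d. Bernoulli$(\pi)$ sequence. Therefore the coarse graph stochastically dominates $\mathbb Q_\pi$.

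The event in Step 1 is increasing. So with probability at least $1-\delta$, the coarse vertex $1$ is joined to infinitely many vertices by supported oriented coarse paths. Every vertex of such a path is rich, so none of its edges was opened by a coin. Each step from $i$ to $j$ therefore gives $z_i\to z_j$ in the original configuration. Thus $\mathbb P_{J'}(z_1\in U^+)\ge1-\delta$. Together with (13), this gives
$$\theta(J')\ge\theta-3\varepsilon-\delta\ge\theta-4\delta.\qquad\square$$

### 6.3 Proof of Theorem 1(c)

By (a), $\mathcal P=\{\beta\theta^2\ge1\}$. This set is closed, because $\beta$ is continuous and $\theta$ is upper semicontinuous. By (b), kernels with $\beta\theta^2>1$ are interior points of $\mathcal P$ and continuity points of $\theta$.

Now suppose $\beta(J)\theta(J)^2=1$. For $0<s<1$, monotonicity gives $\beta(sJ)\theta(sJ)^2\le s<1$, so $sJ\notin\mathcal P$. Hence $J\in\partial\mathcal P$. If $J'\to J$ within $\mathcal P$, then
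$$\theta(J')\ge\beta(J')^{-1/2}\to\theta(J).$$
With upper semicontinuity, this shows that the restriction of $\theta$ to $\mathcal P$ is continuous at $J$. $\square$

### 6.4 Proof of Corollary 2

Each of the three families of kernels is continuous in $\mathcal K$ and nondecreasing in its parameter.

In (i), Theorem 3 with $q=1$ gives $\theta(p,\beta)\to1$ as $p\uparrow1$. In (ii) and (iii), restrict the model to a sublattice $d\mathbb Z$, with $d\ge2$ chosen so that $\inf_{k\ge d}k^2J_k>0$. When the parameter is large, the restricted model satisfies the hypotheses of Theorem 3, so it percolates. When the parameter is small, there is no percolation, by Theorem 1(a).

Since $\mathcal P$ is closed, in each case the percolating parameters form an interval that contains its left endpoint. Unless we are in case (i) with $p_c=0$, the kernel at this endpoint is a limit of non-percolating kernels. It therefore lies in $\partial\mathcal P$, and $\beta\theta^2=1$ there. In (ii), $\beta_c>1$ because $\theta<1$. The continuity in (i) is part of Theorem 1(c). $\square$

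## References

[AKN] M. Aizenman, H. Kesten, C. M. Newman, Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation, *Comm. Math. Phys.* 111 (1987), 505–531.

[AN] M. Aizenman, C. M. Newman, Discontinuity of the percolation density in one dimensional $1/|x-y|^2$ percolation models, *Comm. Math. Phys.* 107 (1986), 611–647.

[BH] J. Bäumler, T. Hutchcroft, A discontinuous percolation phase transition on the hierarchical lattice, arXiv:2512.12124.

[Bh] D. Bhattacharya, Universal critical jump for inverse-square Ising ferromagnets, arXiv:2610.36131.

[DGT] H. Duminil-Copin, C. Garban, V. Tassion, Long-range models in 1D revisited, *Ann. Inst. H. Poincaré Probab. Statist.* 60 (2024); arXiv:2011.04642.

[IN] J. Z. Imbrie, C. M. Newman, An intermediate phase with slow decay of correlations in one dimensional $1/|x-y|^2$ percolation, Ising and Potts models, *Comm. Math. Phys.* 118 (1988), 303–336.

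[LSS] T. M. Liggett, R. H. Schonmann, A. M. Stacey, Domination by product measures, *Ann. Probab.* 25 (1997), 71–95.

[MSV] D. H. U. Marchetti, V. Sidoravicius, M. E. Vares, Oriented percolation in one-dimensional $1/|x-y|^2$ percolation models, *J. Stat. Phys.* 139 (2010); arXiv:math/0506404. Early version: mp_arc 05-221.

[NS] C. M. Newman, L. S. Schulman, One dimensional $1/|j-i|^s$ percolation models: the existence of a transition for $s\le2$, *Comm. Math. Phys.* 104 (1986), 547–571.
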